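\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\epsilon}\newcommand{\wt}{\widetilde}\newcommand{\uk}{\underline k}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}\newcommand{\cV}{\mathcal V}\newcommand{\cA}{\mathcal A}

\begin{document}

\title[The five-wave kinetic equation for 2D gravity waves]{The five-wave kinetic equation for 2D gravity waves:\\ long-term regularity and the onset of wave turbulence}
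\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional gravity water waves system on a large torus, for random data of amplitude $\eps$ and large total energy.

Our first theorem shows that, with high probability, solutions stay smooth up to time $\eps^{-3+}$. This is the time scale announced by Deng, Ionescu and Pusateri together with their quintic energy inequality. The best previous result was $\eps^{-8/3+}$, and individual Feynman diagrams diverge after that time.

Our second theorem derives the five-wave kinetic equation of Dyachenko, Lvov and Zakharov from the full quasilinear system. For a Gaussian sea with its second order bound waves, and for $\eps^{-2-}\le t\le\eps^{-3+}$, the wave spectrum changes to leading order by $\eps^6t$ times the five-wave collision operator. This describes the onset of the kinetic regime; we do not reach the kinetic time $\eps^{-6}$.

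The proofs estimate no diagrams. They rest on operator bounds for the evolution of cumulants, in which the necessary cancellations are explicit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The gravity water waves system}
Consider an irrotational ideal fluid of infinite depth in two dimensions, with gravity $1$ and no surface tension. Let the interface be the graph of $h(t,\cdot)$ over $\T_R=\R/(2\pi R\Z)$, and let $\phi$ be the trace of the velocity potential. With $G(h)$ the Dirichlet--Neumann operator, the motion is governed by
\begin{equation}\label{WW}
\partial_th=G(h)\phi,\qquad \partial_t\phi=-h-\frac12\phi_x^2+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)}.
\end{equation}
The Hamiltonian is $\mathcal H=\frac12\int(h^2+\phi\,G(h)\phi)\,dx$. We take $h$ of mean zero and consider $\phi$ modulo constants.

Set $L=2\pi R$, $\Z_R=(\Z/R)\setminus\{0\}$, $\omega(\xi)=|\xi|^{1/2}$, and write $f=L^{-1/2}\sum_{\xi\in\Z_R}f_\xi e^{i\xi x}$. For an amplitude $\eps\ll1$ we define the complex unknowns $a$ and $u$ by
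\begin{equation}\label{defa}
\eps a=2^{-1/2}\big(|\partial_x|^{-1/4}h+i|\partial_x|^{1/4}\phi\big),\qquad u=h+i|\partial_x|^{1/2}\phi=\sqrt2\,\eps|\partial_x|^{1/4}a.
\end{equation}
Fix a spectrum $n\in C^2(\R)$, $n\ge0$, such that $n,n',n''$ decay faster than any power. With $\gamma_\xi$ independent standard complex Gaussians, the initial data are
\begin{equation}\label{data}
a(0)=g+\vartheta\eps\,\mathcal Q(g),\qquad g_\xi=\sqrt{n(\xi)}\,\gamma_\xi,\qquad\vartheta\in\{0,1\}.
\end{equation}
Here $\mathcal Q$ is the quadratic part of the normal form transformation, defined in Lemma \ref{NF}. For $\vartheta=0$ the data are Gaussian. For $\vartheta=1$ they are Gaussian free waves together with their second order Stokes corrections. The energy is of size $\eps^2R$, which is large in our regime.

\subsection{Motivation and main ideas}
Wave turbulence theory, which for water waves goes back to Hasselmann \cite{Has}, predicts that the spectrum of a random sea obeys a kinetic equation. For the cubic Schr\"odinger equation the onset of this description was established in \cite{BGHS,CG}, and Deng and Hani \cite{DH1,DH2} justified it at the kinetic time and beyond.

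For 2D gravity waves there are no three-wave resonances, and the four-wave amplitude vanishes on all nontrivial resonances \cite{DZ,CW}. The expected kinetic equation, found formally by Dyachenko, Lvov and Zakharov \cite{DLZ}, is therefore driven by five-wave interactions and acts at times $\eps^{-6}$.

Deng, Ionescu and Pusateri began the rigorous study of this problem. In \cite{DIP1} they proved a quintic energy inequality, which propagates regularity up to times $\eps^{-3}$ as long as the solution has size $\eps$ in $L^\infty$, and they announced a probabilistic result on that time scale. In \cite{DIP2} they obtained the $L^\infty$ bounds up to time $\eps^{-8/3+}$. They also exhibited diagrams that diverge afterwards with no apparent cancellation, and asked whether approximate integrability could help. The same exponent limits the recent work of L\"u \cite{Lu} on quasilinear MMT models; see also \cite{Va,VW} for semilinear problems in one dimension. The survey of the problem in \cite{DIP3} lists the derivation of a kinetic equation from the water waves system as open.

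We keep the scheme of \cite{DIP1,DIP2}, in which high frequencies are controlled by the energy inequality. We replace the diagrammatic analysis of the low frequencies with three ingredients.

\smallskip
(1) {\it An operator bound for cumulants.} Linearized at a Gaussian, the quartic interaction acts on cumulants by replacing one wave with three, three with one, or two with two. The last operation is dangerous when the momentum $P$ of the pair is small. In this formulation, however, it comes with the factor $n(\xi+P)-n(\xi)$. As a result all three operations have square root cancellation in time, in operator norm.

\smallskip
(2) {\it Approximate integrability.} The Gaussian measure fails to be invariant because of a quartic source term. This term is divisible by the four-wave phase, so it only creates a small static correction. All other departures from Gaussianity are small enough to be estimated without cancellation.

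\smallskip
(3) {\it Stability from symplecticity.} The linearized cumulant equation bounds every Wiener chaos component of the perturbation series. This gives pointwise bounds for the series and polynomial bounds for its derivative in the data. The derivative is symplectic, so its inverse is bounded too, and we can compare the series with the true solution.

\smallskip
Cumulant hierarchies are classical in wave turbulence; see \cite{BN,LM}. The splitting of a generator into parts that raise, preserve and lower the degree is borrowed from the theory of particle systems \cite{LQSY}. The cancellation in (1) is related to that of the irregular chains in \cite{DH1}. A frequency renormalization is also used in \cite{DIP2}, and a direct comparison with a finite expansion in \cite{Lu}.

\subsection{Long-term regularity of random solutions}
Define the corrected dispersion relation
\begin{equation}\label{Gamma}
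\wt\omega=\omega+\eps^2\Gamma,\qquad \Gamma(\xi)=\frac1\pi\int_\R\xi\eta\min(|\xi|,|\eta|)\,n(\eta)\,d\eta.
\end{equation}

\begin{theorem}\label{Thm1}
Let $\delta\in(0,1/2)$, $A\ge3$ and $N\ge6$. There is $c>0$ such that the following holds for all sufficiently small $\eps$, all $R\in[\eps^{-3},\eps^{-A}]$ and $\vartheta\in\{0,1\}$. On an event $\mathcal G$ of probability at least $1-\exp(-\eps^{-c})$, the system \eqref{WW} with data \eqref{data} has a unique smooth solution on $[0,T]$, where
$$T=\eps^{-3+\delta}.$$
Moreover, for all $t\in[0,T]$,
\begin{equation}\label{conc1}
\|u(t)\|_{W^{6,\infty}}+R^{-1/2}\|u(t)\|_{H^N}\le\eps^{1-\delta},\qquad \big\|a(t)-e^{-it\wt\omega(-i\partial_x)}g\big\|_{L^\infty}\le\eps^c.
\end{equation}
\end{theorem}

\subsubsection{Remarks}
(1) {\it The time of existence.} Up to the loss $\eps^\delta$, this is the full range allowed by the energy inequality of \cite{DIP1}. Our assumptions are somewhat stronger than those of \cite{DIP2}, which allows Lipschitz energy spectra and smaller tori.

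(2) {\it Divergent diagrams.} We show that the terms of the renormalized perturbation series decay geometrically up to time $T$. The divergences of individual diagrams therefore cancel in the sum, at every order.

\subsection{The five-wave kinetic equation}
Let $\mathcal T(\xi_1,\dots,\xi_5)$ be the five-wave amplitude of the Birkhoff normal form, defined in \eqref{defT}. Writing $f_j=f(\xi_j)$, the collision operator $\mathcal K$ is given in weak form by
\begin{equation}\label{coll}
\begin{split}
\int_\R\chi\,\mathcal K(n)\,d\xi=\frac1{48\pi^2}\int_{\R^5}&\mathcal T^2\,(\chi_1+\chi_2+\chi_3-\chi_4-\chi_5)\,n_1\cdots n_5\Big(\frac1{n_1}+\frac1{n_2}+\frac1{n_3}-\frac1{n_4}-\frac1{n_5}\Big)\\
&\times\delta_0(\xi_1+\xi_2+\xi_3-\xi_4-\xi_5)\,\delta_0(\omega_1+\omega_2+\omega_3-\omega_4-\omega_5)\,d\xi_1\cdots d\xi_5.
\end{split}
\end{equation}
The kinetic equation of \cite{DLZ} is $\partial_tn=\eps^6\mathcal K(n)$. For a real function $\chi\in C_c^2(\R)$ with $\chi(0)=0$ we measure the spectrum of the solution, and its change, by
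$$S_\chi(t)=\frac1R\sum_{\xi\in\Z_R}\chi(\xi)|a_\xi(t)|^2,\qquad \Delta_\chi(t)=\eps\int_{t-1/\eps}^tS_\chi(s)\,ds-S_\chi(0).$$

\begin{theorem}\label{Thm2}
In the setting of Theorem \ref{Thm1}, let $\vartheta=1$. Then, as $\eps\to0$,
\begin{equation}\label{conc2}
\E\big[\mathbf 1_{\mathcal G}\Delta_\chi(t)\big]=\eps^6t\Big(\int_\R\chi\,\mathcal K(n)\,d\xi+o(1)\Big),
\end{equation}
uniformly for $\eps^{-2-\delta}\le t\le\eps^{-3+\delta}$ and $R\in[\eps^{-3},\eps^{-A}]$. The variance of $\mathbf 1_{\mathcal G}\Delta_\chi(t)$ is at most $\eps^{-\delta}R^{-1}$. In particular, if $R\ge\eps^{-8}$ then $\Delta_\chi(t)/(\eps^6t)$ converges in probability to $\int\chi\,\mathcal K(n)\,d\xi$.
\end{theorem}

\subsubsection{Remarks and main ideas}
(1) {\it What is derived.} The theorem identifies the first kinetic correction, as \cite{BGHS} does for the Schr\"odinger equation. It holds almost up to the square root of the kinetic time; the derivation at the kinetic time remains open. To our knowledge this is the first derivation of a kinetic equation from the 2D water waves system. The amplitude $\mathcal T$ does not vanish identically on the resonant set \cite{CW,DLZ}.

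(2) {\it The range of times.} The law concerns the physical unknown $a$. Its spectrum has transients, and our error terms are of size $\eps^4$ up to small losses, so we need $t\gg\eps^{-2}$. The choice $\vartheta=1$ removes an initial layer of size $\eps^2$. The short time average in $\Delta_\chi$ removes the oscillations of the bound waves.

(3) {\it Ideas of the proof.} The signal $\eps^6t$ is much smaller than the formal size of the four-, five- and six-wave terms. We remove the four-wave term by modifying the observable. The Gaussian averages of all other terms vanish by time reversibility. What remains is bilinear in two five-wave terms, and we need each of them only to leading order.

\subsection{Organization}
Section \ref{Prelim} contains notation and elementary estimates. In Section \ref{SecNF} we introduce the normal form and a formal solution. The main estimates are proved in Section \ref{SecCum}. We deduce Theorem \ref{Thm1} in Section \ref{SecReg} and Theorem \ref{Thm2} in Section \ref{SecKin}. The proofs of Lemmas \ref{analytic} and \ref{NF} are postponed to Section \ref{SecTech}.

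\section{Preliminaries}\label{Prelim}

\subsection{Forms and fields}
An index is a pair $k=(\iota,\xi)\in\{+,-\}\times\Z_R$. We set $\bar k=(-\iota,\xi)$ and $p(k)=\iota\xi$. We identify a function $b$ with the vector $z_{(+,\xi)}=b_\xi$, $z_{(-,\xi)}=\overline{b_\xi}$. For a tuple $\uk=(k_1,\dots,k_r)$ and a function $f$ let
$$z^{\uk}=\prod z_{k_j},\quad p(\uk)=\sum p(k_j),\quad\langle\uk\rangle=1+\max|\xi_j|,\quad f_\Sigma(\uk)=\sum\iota_jf(\xi_j).$$
The phases are $\Omega=\omega_\Sigma$ and $\wt\Omega=\wt\omega_\Sigma$.

A {\it form} $P$ and a {\it field} $V$ are finite sums of expressions
$$P(z)=L^{1-r/2}\sum_{p(\uk)=0}P(\uk)z^{\uk},\qquad V_k(z)=L^{(1-d)/2}\sum_{p(\uk)=p(k)}V(k;\uk)z^{\uk},$$
of degrees $r\ge2$ and $d\ge1$. Their symbols are symmetric in $\uk$ and bounded by $C\langle\uk\rangle^C$, uniformly in $\eps$ and $R$. The Poisson bracket is $\{P,Q\}=-i\sum_k\iota\,\partial_{z_k}P\,\partial_{z_{\bar k}}Q$. Brackets and compositions preserve these classes, since each new index is determined up to its sign by momentum conservation.

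A symbol is {\it even} or {\it odd} according to its behavior when every $k_j$ is replaced with $\bar k_j$. The bracket of two even forms is odd, and the bracket of an even and an odd form is even. Let $N_f=\sum f(\xi)|b_\xi|^2$. Then $\{P,N_f\}$ has symbol $-if_\Sigma P$.

\subsection{Parameters and formal series}
We fix
$$\theta=\delta/100,\qquad\varrho=\eps^\theta,\qquad\lambda=\eps/\varrho,\qquad m=\lceil100A/\theta\rceil,\qquad K=\eps^{-\kappa}.$$
Thus $T\le R$ and
\begin{equation}\label{small}
\varrho^m\le R^{-100},\qquad\lambda+\lambda^2T^{1/2}+\lambda^3T\lesssim\varrho^{90}.
\end{equation}
Implicit constants may depend on $n,\chi,\delta,A,N$. We write $X\lessapprox Y$ if $X\lesssim K^CY$ with $C$ depending only on $m$; in particular $\log R\lessapprox1$. Only finitely many such exponents occur. We choose $\kappa>0$ so small that the constant implied by each $\lessapprox$ is at most $\varrho^{-1/2}$ for small $\eps$.

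Let $\A=\mathbb C[\sigma]/(\sigma^{m+1})$. For a series with coefficients in a normed space we set $\|\sum\sigma^jx_j\|=\sum\lambda^j\|x_j\|$. Then $\A$ is a Banach algebra in which $\sigma$ has norm $\lambda$, and evaluation at $\sigma=\eps$ does not increase norms. Forms and fields may have coefficients in $\A$ of bounded norm.

\subsection{Counting estimates}
By \eqref{Gamma}, $\Gamma(0)=0$, $\Gamma$ is continuous, and $|\Gamma'|+|\Gamma''|\lesssim1$ away from the origin. Hence, if $0<|\xi|,|\eta|\le\Lambda\lesssim K$,
$$|\wt\omega'(\xi)-\wt\omega'(\eta)|\gtrsim\Lambda^{-3/2}|\xi-\eta|.$$
On a line $\iota_1\xi_1+\iota_2\xi_2=P$ the derivative of $\wt\Omega(k_1,k_2)$ in $\xi_1$ is $\iota_1(\wt\omega'(\xi_1)-\wt\omega'(\xi_2))$. It changes sign $O(1)$ times. So, for any $P,\alpha\in\R$ and $r,\tau>0$,
\begin{equation}\label{count}
\#\big\{p(k_1,k_2)=P,\ |\xi_j|\le\Lambda,\ |\xi_1-\xi_2|\ge r,\ |\wt\Omega-\alpha|\le\tau^{-1}\big\}\lesssim1+\frac{\Lambda^{3/2}R}{r\tau}.
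\end{equation}

\begin{lemma}\label{sums}
Let $1\le\tau\le R$, $\alpha\in\R$ and $\mu(x)=\min(\tau,|x|^{-1})$. In the sums below the signs and the total momentum $P$ are fixed, and $|\xi_j|\lesssim K$.

(i) For triples, $L^{-2}\sum\mu(\wt\Omega-\alpha)^2\lessapprox\tau$.

(ii) For pairs, $L^{-1}\sum\mu(\wt\Omega-\alpha)\lessapprox\tau^{1/2}$ if $\iota_1=\iota_2$, and $L^{-1}\sum\mu(\wt\Omega-\alpha)\lessapprox|P|^{-1}$ if $\iota_1\ne\iota_2$.
\end{lemma}

\begin{proof}
Cover the range of $\wt\Omega$ with intervals of length $1/\tau$. The suprema of $\mu$ and $\mu^2$ on these intervals have sums $\lessapprox\tau$ and $\lesssim\tau^2$. So it suffices to show that the number of tuples in one interval is $\lessapprox R^2/\tau$, $R\tau^{-1/2}$ and $R/(|P|\tau)$ in the three cases.

For pairs with opposite signs use \eqref{count} with $r=|P|$. For equal signs use it with $r=\tau^{-1/2}$, and note that $O(1+rR)$ pairs have $|\xi_1-\xi_2|<r$.

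For triples we may assume either that $\iota_1\ne\iota_2$, or that all signs agree and $|\xi_1-\xi_2|$ is the largest difference. There are $\lessapprox R$ triples with $\xi_1=\xi_2$. If $|\xi_1-\xi_2|\approx r\ge1/R$, then in both cases $\xi_3$ takes $O(rR)$ values. Apply \eqref{count} and sum over dyadic $r$.
\end{proof}

\subsection{Oscillatory integrals in time}
For a function $y$ on $[0,\tau]$ with values in a normed space let
$$\|y\|_\tau=\sup_t\|y(t)\|+\tau^{1/2}\sup_{s\ne t}\frac{\|y(t)-y(s)\|}{|t-s|^{1/2}}.$$
Clearly $\|\int_0^\cdot f\|_\tau\le2\tau\sup\|f\|$. We also need an endpoint form of Young's estimate \cite{You}.

\begin{lemma}\label{Young}
Let $\cA(t)$ be linear operators with $\|\cA(t)\|\le1$ and $\|\int_I\cA\,dt\|\le|I|^{1/2}$ for all intervals $I\subset[0,\tau]$. Then $\|\int_0^\cdot\cA y\,dt\|_\tau\lesssim\tau^{1/2}\log(2+\tau)\|y\|_\tau$.
\end{lemma}

\begin{proof}
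Assume $\|y\|_\tau=1$ and fix $I$. Divide $I$ into $2^j$ equal parts, and let $y_j$ be the step function that agrees with $y$ at their left endpoints. Then $\|\int_I\cA y_0\|\le|I|^{1/2}$ and
$$\Big\|\int_I\cA(y_{j+1}-y_j)\Big\|\le2^j(2^{-j}|I|)^{1/2}(2^{-j}|I|/\tau)^{1/2}\le|I|^{1/2}.$$
Once $2^j\ge\tau$ we have $\|\int_I\cA(y-y_j)\|\le|I|2^{-j/2}\le|I|^{1/2}$.
\end{proof}

\subsection{The water waves flow}
Smooth data give a unique local smooth solution of \eqref{WW}, which continues as long as $\|u\|_{H^7}$ stays bounded; see \cite{ABZ} and \cite[Theorem 1.3]{BFP}.

Let $E_N=\|h+i|\partial_x|^{1/2}(\phi-T_Bh)\|_{H^N}$, where $B$ is the vertical velocity on the interface and $T_B$ is the paraproduct. We use \cite[Theorem 1.1 and Lemma 3.1]{DIP1} in the following form. If $N\ge6$, $R\ge2$, and a smooth solution satisfies $\log R\cdot\|u\|_{W^{6,\infty}}\le\varepsilon\ll1$ on $[0,t]$, then, uniformly in $R$,
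\begin{equation}\label{energy}
E_N(t)^2\lesssim E_N(0)^2+\varepsilon^3t\sup_{[0,t]}E_N^2,\qquad\|u\|_{H^{N-1}}\lesssim E_N\lesssim\|u\|_{H^{N+1}}.
\end{equation}
The logarithm accounts for the sum over low dyadic frequencies in the $L^\infty$-type norms of \cite{DIP1}.

Associate $(h,\phi)$ to $a$ by \eqref{defa} with $\eps=1$, and let $H^\sigma(a)=\sigma^{-2}\mathcal H(\sigma h,\sigma\phi)$. Then \eqref{WW} reads
$$\partial_ta=X^\eps(a),\qquad X^\sigma=-i\,\partial_{\bar a}H^\sigma.$$

\begin{lemma}\label{analytic}
There is $c_0>0$, independent of $R$, such that $X^\sigma$ extends to an $L^2$-valued holomorphic function of complex $(\sigma,h,\phi)\in\mathbb C\times H^4\times H^4$ on the set $\{|\sigma|<1,\ \|\sigma h\|_{C^3}<c_0\}$. On this set $\|X^\sigma\|_{L^2}\lesssim R^{1/4}(1+\|h\|_{H^4}+\|\phi\|_{H^4})^2$.
\end{lemma}

\section{Normal forms and the formal solution}\label{SecNF}

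\subsection{The Birkhoff normal form}
Expand $H^\sigma=N_\omega+\sum_{r\ge3}\sigma^{r-2}H_r$. Let $F_3$ have symbol $iH_3/\Omega$, and set
\begin{equation}\label{defZ5}
Y_4=H_4+\tfrac12\{H_3,F_3\},\qquad Z_5=H_5+\{H_4,F_3\}+\tfrac13\{\{H_3,F_3\},F_3\}.
\end{equation}
The amplitude in \eqref{coll} is
\begin{equation}\label{defT}
\mathcal T(\xi_1,\dots,\xi_5)=5!\,Z_5\big((+,\xi_1),(+,\xi_2),(+,\xi_3),(-,\xi_4),(-,\xi_5)\big).
\end{equation}

\begin{lemma}\label{NF}
There is a formal symplectic map $\cB(b)=b+\sigma\mathcal Q(b)+\cdots$, whose $\sigma^j$ coefficient is a field of degree $j+1$, such that $\mathcal Q(b)=\{b,F_3\}$ and
$$H^\sigma\circ\cB=N_\omega+\sum_{r=4}^{m+2}\sigma^{r-2}Z_r\quad\text{in }\A.$$
Each $Z_r$ is an even form of degree $r$, and $Z_5$ is given by \eqref{defZ5}. Moreover:

(i) For triples with $p(\uk)=0$ we have $|\Omega|\gtrsim\min|\xi_j|^{1/2}$. Also $|f_\Sigma|\lesssim\langle\uk\rangle^{1/2}|\Omega|$ for every Lipschitz function $f$ with $f(0)=0$.

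(ii) Up to permutations, $Z_4$ is supported on the signs $(+,+,-,-)$. On its support
$$|\Omega|\gtrsim\langle\uk\rangle^{-3/2}|\xi_1-\xi_3||\xi_1-\xi_4|.$$

(iii) $12\,Z_4\big((+,\xi),(+,\eta),(-,\xi),(-,\eta)\big)=\xi\eta\min(|\xi|,|\eta|)$.

(iv) The symbol $Z_5$ does not depend on $R$, is continuous where all $\xi_j\ne0$, and satisfies $|Z_5|\lesssim\langle\uk\rangle^C\prod|\xi_j|^{1/4}$.
\end{lemma}

Consider a symbol with signs $(+,+,-,-)$ and bounded second derivatives, which vanishes when $\xi_1=\xi_3$ and when $\xi_1=\xi_4$. By (ii), its quotient by $\Omega$ is polynomially bounded on the support of $Z_4$. We define the quotient to be $0$ where $\Omega=0$. This is how approximate integrability enters the proof.

\subsection{The formal solution}
Let $\varphi$ be a smooth cutoff supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Set $g_K=\varphi(-i\partial_x/K)g$ and $n_K=\varphi(\cdot/K)^2n$. Let
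$$\cV=\sigma^2(Z_4-N_\Gamma)+\sum_{r=5}^{m+2}\sigma^{r-2}Z_r,\qquad\mathcal M=\cB^{-1}\circ(\mathrm{Id}+\vartheta\sigma\mathcal Q)=\mathrm{Id}+O(\sigma^{1+\vartheta}).$$
We define the $\A$-valued function $b(t)$ by solving, order by order in $\sigma$,
\begin{equation}\label{formal}
\partial_tb=\{b,N_{\wt\omega}+\cV\},\qquad b(0)=\mathcal M(g_K)+\zeta.
\end{equation}
Note that $\wt\omega$ contains $\eps$ and not $\sigma$. The function $\zeta$ serves only to differentiate in the data, and is set to $0$ afterwards. Let
$$\mathsf a(t)=\cB(b(t))=\sum_j\sigma^j\mathsf a_j(t),\qquad\Phi(t)=\partial_\zeta\mathsf a(t)=\sum_j\sigma^j\Phi_j(t).$$
Since $N_{\wt\omega}+\cV=H^\sigma\circ\cB+(\eps^2-\sigma^2)N_\Gamma$, we have
\begin{equation}\label{eqa}
\partial_t\mathsf a=X^\sigma(\mathsf a)+(\eps^2-\sigma^2)\mathsf Y(b),\qquad\mathsf Y(b)=D\cB(b)(-i\Gamma b).
\end{equation}

The coefficient $\mathsf a_j$ is a polynomial of degree at most $j+1$ in $g_K$, with frequencies $|\xi|\le(j+1)K$. The real-linear operator $\Phi_j$ changes $|\xi|$ by at most $jK$. The series $\Phi$ is symplectic and invertible, so for the inner product $(f,f')=\mathrm{Re}\int f\overline{f'}$ we have
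\begin{equation}\label{sympl}
\Phi\,i\,\Phi^*\,i=-\mathrm{Id}\quad\text{modulo }\sigma^{m+1}.
\end{equation}
We denote by $\Pi$ the projection onto $|\xi|\le(2m+1)K$.

\section{Estimates on cumulants}\label{SecCum}

\subsection{Generating functions}
Introduce dual variables $J_k$, with $\partial_k=\partial/\partial J_k$. For the vector $z(t)$ associated with $b(t)$ let
$$\cW(t)=\log\E\,e^{J\cdot z(t)},\qquad\cC=\log\E\,e^{J\cdot g_K}=\sum_\xi n_K(\xi)J_{(+,\xi)}J_{(-,\xi)}.$$
The function $e^{J\cdot z}$ is the exponential of a linear function of $g_K$ times a polynomial, because $\sigma^{m+1}=0$. Hence $\cW$ is a polynomial in $J$. It has degree $\lesssim1$ and involves only frequencies $|\xi|\lesssim K$. The same is true of every polynomial in $J$ below.

For $\cY=\sum_r\sum_{\uk}y_r(\uk)J^{\uk}$, with $y_r$ symmetric, we set
$$\|\cY\|=\sum_r\|y_r\|_{\ell^2},\qquad\|\cY\|_*=L^{-1/2}\|\cY\|.$$
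We call $\cY$ {\it invariant} if each $y_r$ is supported on $p(\uk)=0$. We call it {\it regular} if, in addition, $|y_r|\lessapprox L^{1-r/2}$; in this case $\|\cY\|_*\lessapprox1$. By translation invariance $\cW$ is invariant, and $\cC$ is regular. We also write $\Omega$ and $\wt\Omega$ for the operators that multiply $y_r(\uk)$ by these phases.

For a field $V$ and a form $P$ define
$$\cF_V(\cW)=e^{-\cW}\sum_kJ_kV_k(\partial)e^{\cW},\qquad\langle P\rangle_\cW=L^{-1}e^{-\cW}P(\partial)e^{\cW}\big|_{J=0}.$$
We write $\cF_P$ when $V=\{z,P\}$. If $\cW$ is the generating function of $z$, then $\langle P\rangle_\cW=L^{-1}\E P(z)$. If $\partial_tz=V(z)$, then $\partial_t\cW=\cF_V(\cW)$. In particular \eqref{formal} gives
\begin{equation}\label{Hopf}
\partial_t\cW=-i\wt\Omega\cW+\cF_\cV(\cW).
\end{equation}

\begin{lemma}\label{crude}
(i) $\cF_V(\cW)$ and $\langle P\rangle_\cW$ are finite sums of multilinear expressions in $\cW$, denoted $\cF(\cdot)$ and $\ell(\cdot)$. If $\cW_2,\dots,\cW_\beta$ are invariant and $\cW_1$ is arbitrary, then for the arguments in any order
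$$\|\cF(\cW_1,\dots,\cW_\beta)\|\lessapprox\|\cW_1\|\prod_{i\ge2}\|\cW_i\|_*,\qquad|\ell(\cW_1,\dots,\cW_\beta)|\lessapprox\prod_{i\ge1}\|\cW_i\|_*.$$

(ii) If $\cW$ is regular then so is $\cF_V(\cW)$. Moreover the differential of $\langle P\rangle$ at $\cW$ is $\cU\mapsto L^{-1}P'(\partial)\cU|_{J=0}$, where the symbols of the form $P'$ are $\lessapprox1$.

(iii) Let $\cW$ be even. If $P$ is even then $\cF_P(\cW)$ is odd. If $P$ is odd then $P'$ is odd and $\langle P\rangle_\cW=0$.
\end{lemma}

\begin{proof}
We have $e^{-\cW}\partial_{k_1}\cdots\partial_{k_d}e^{\cW}=\sum\prod_i\partial^{B_i}\cW$, where the sum runs over partitions of $\{1,\dots,d\}$ into blocks $B_1,\dots,B_\beta$. Fix a partition and place $\cW_i$ in the block $B_i$. We may assume that $\cW_i$ is homogeneous, with coefficient $w_i(\uk_{B_i},l_i)$, where the tuple $l_i$ lists the undifferentiated indices. Put
$$f_i(q,l_i)=L^{-(|B_i|-1)/2}\sum_{p(\uk_{B_i})=q}|w_i(\uk_{B_i},l_i)|.$$
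The sum has $\lessapprox L^{|B_i|-1}$ terms, so $\|f_i\|_{\ell^2}\lessapprox\|\cW_i\|$ by Cauchy--Schwarz. For $i\ge2$ only $q=-p(l_i)$ occurs. Before symmetrization, the coefficient of $J_kJ^{l_1}\cdots J^{l_\beta}$ in the output is therefore
$$\lessapprox L^{-(\beta-1)/2}f_1\Big(p(k)+\sum_{i\ge2}p(l_i),\,l_1\Big)\prod_{i\ge2}f_i(-p(l_i),l_i).$$
Summing the square over $(k,l_1)$ first gives the bound for $\cF$.

For $\ell$ all the $l_i$ are empty and all blocks have momentum zero. The expression is $\lessapprox L^{-\beta/2}\prod f_i(0)$, which proves (i).

In (ii), a block containing a regular polynomial contributes $\lessapprox L^{|B_i|-1}L^{1-(|B_i|+|l_i|)/2}$. Multiplying these factors gives the stated normalizations. Part (iii) follows by replacing all indices with their conjugates, since $\{z_k,P\}=-i\iota\,\partial_{z_{\bar k}}P$.
\end{proof}

\subsection{The Gaussian terms}
For a form $P$ let $P^\flat(z)=\E P(z+g_K)$. Since $e^{-\cC}\partial_ke^{\cC}=\partial_k+n_K(\xi)J_{\bar k}$, Wick's formula reads
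\begin{equation}\label{Wick}
e^{-\cC}P(\partial)e^{\cC}=P^\flat\big((\partial_k+n_K(\xi)J_{\bar k})_k\big),\quad\text{with all derivatives written to the right.}
\end{equation}
For even $P$ it follows, after symmetrization, that $\cF_P(\cC)=\cS[P^\flat]$. Here, on forms of degree $r$,
\begin{equation}\label{source}
\cS[P]=-iL^{1-r/2}\sum_{p(\uk)=0}P(\uk)\Theta(\uk)J^{\uk},\qquad\Theta(\uk)=\sum_i\iota_i\prod_{j\ne i}n_K(\xi_j).
\end{equation}
Note that $\cS[N_f]=0$.

By Lemma \ref{NF} (iii), the quadratic part of $Z_4^\flat$ is $N_{\Gamma_R}$, where $\Gamma_R(\xi)=2L^{-1}\sum_\eta\xi\eta\min(|\xi|,|\eta|)n_K(\eta)$. This is a Riemann sum for \eqref{Gamma}, so
\begin{equation}\label{flat}
(Z_4-N_\Gamma)^\flat=Z_4+N_{\Gamma_R-\Gamma}+\text{const},\qquad|\Gamma_R-\Gamma|\lessapprox R^{-1}\ \text{ for }|\xi|\lesssim K.
\end{equation}

The next lemma contains the main cancellation.

\begin{lemma}\label{key}
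Let $I$ be an interval with $|I|\le R$.

(i) If $\cS$ is regular and odd, then $\|\int_Ie^{it\wt\Omega}\cS\,dt\|_*\lessapprox|I|^{1/2}$.

(ii) Let $\cA$ be the differential of $\cF_{Z_4-N_\Gamma}$ at $\cC$, and $\cA(t)=e^{it\wt\Omega}\cA e^{-it\wt\Omega}$. On all polynomials under consideration, invariant or not,
$$\|\cA(t)\|\lessapprox1,\qquad\Big\|\int_I\cA(t)\,dt\Big\|\lessapprox|I|^{1/2}.$$
\end{lemma}

\begin{proof}
The bound for $\cA(t)$ follows from Lemma \ref{crude}. So we may assume $\tau=|I|\ge1$. We use $|\int_Ie^{itx}dt|\le2\mu(x)$.

(i) In degree $r\ge3$, fix all but three indices and apply Lemma \ref{sums} (i). In degree $2$ the coefficient at $(k,\bar k)$ vanishes, since it is symmetric and odd. For the pairs $((\iota,\xi),(\iota,-\xi))$ we have $|\wt\Omega|\ge|\xi|^{1/2}$, and $L^{-1}\sum|\xi|^{-1}\lessapprox1$. There are no invariant terms of degree $1$.

(ii) By \eqref{Wick} and \eqref{flat}, $\cA$ consists of a diagonal operator of norm $\lessapprox R^{-1}$, which is acceptable, and of the terms with at least one derivative in
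$$-4iL^{-1}\sum_{k,k_2,k_3,k_4}\iota\,Z_4(\bar k,k_2,k_3,k_4)\,J_k\prod_{j=2}^4\big(\partial_{k_j}+n_K(\xi_j)J_{\bar k_j}\big).$$
Each term has the form $\sum M(l;l')J^l\partial^{l'}$, with tuples $l,l'$ of equal momentum. Its norm on polynomials of bounded degree is bounded by a constant times the $\ell^2\to\ell^2$ norm of the matrix $M$. Conjugation and integration over $I$ multiply $M(l;l')$ by a factor at most $2\mu(\wt\Omega(l)-\wt\Omega(l'))$.

If there are one or three derivatives, then one of $l,l'$ is a single index. For a fixed sign of that index, the corresponding columns or rows have disjoint supports. Each has squared norm $\lessapprox L^{-2}\sum\mu^2\lessapprox\tau$ by Lemma \ref{sums} (i).

If there are two derivatives, we may symmetrize in the two indices of $l=(k,k')$, where $k'=(\iota',\xi')$. This gives
$$|M(l;l')|\lessapprox L^{-1}\big|\iota\,n_K(\xi')+\iota'n_K(\xi)\big|.$$
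By Lemma \ref{NF} (ii), the signs in $l$ and in $l'$ have the same sum. If $\iota=\iota'$, Schur's test and Lemma \ref{sums} (ii) give the bound $\lessapprox\tau^{1/2}$. If $\iota\ne\iota'$, the last factor is $\lesssim|\xi-\xi'|=|P|$, where $P$ is the common momentum of $l$ and $l'$. This cancels the loss $|P|^{-1}$ in Lemma \ref{sums} (ii), and Schur's test gives the bound $\lessapprox1$.
\end{proof}

\subsection{The cumulants of the formal solution}
For the signs $(+,+,-,-)$, the symbol $\Theta$ vanishes when $\xi_1=\xi_3$ and when $\xi_1=\xi_4$. By the remark after Lemma \ref{NF}, the polynomial
$$\cU^0=-L^{-1}\sum_{p(\uk)=0}\frac{Z_4\Theta}{\Omega}(\uk)J^{\uk}$$
is regular and even, and $i\Omega\,\cU^0=\cS[Z_4]$. We define
$$\cW^0=\cC+\sigma^2\cU^0,\qquad y(t)=e^{it\wt\Omega}\big(\cW(t)-\cW^0\big),\qquad\|y\|_{*,\tau}=L^{-1/2}\|y\|_\tau.$$

\begin{proposition}\label{cum}
For $\tau\le T$ we have $\|y\|_{*,\tau}\lessapprox\lambda^{1+\vartheta}+\lambda^3\tau^{1/2}$. If $\vartheta=1$ and $\frac12\eps^{-2-\delta}\le\tau\le T$, then
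\begin{equation}\label{lead}
\Big\|y-\sigma^3\int_0^\cdot e^{is\wt\Omega}\cS[Z_5^\flat]\,ds\Big\|_{*,\tau}\lessapprox\varrho^{50}\lambda^3\tau^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: the initial data.} Let $\mathcal M_s$, $s\in[0,1]$, be the map $\mathcal M$ with $\sigma$ replaced by $s\sigma$. It is the flow of the field $W_s=(\partial_s\mathcal M_s)\circ\mathcal M_s^{-1}=O(\sigma^{1+\vartheta})$. The generating function of $\mathcal M_s(g_K)$ solves $\partial_s\cW=\cF_{W_s}(\cW)$ and equals $\cC$ at $s=0$. Lemma \ref{crude} (i) and a continuity argument give $\|y(0)\|_*\lessapprox\lambda^{1+\vartheta}$.

{\bf Step 2: the equation.} By \eqref{Hopf},
$$\partial_ty=e^{it\wt\Omega}\cS+\sigma^2\cA(t)y+\mathcal R,\qquad\cS=-i\wt\Omega\cW^0+\cF_\cV(\cW^0).$$
Lemma \ref{crude} (i) gives $\|\mathcal R\|_*\lessapprox\lambda^3\|y\|_*+\lambda^2\|y\|_*^2$ as long as $\|y\|_*\le1$. In $\cS$ the terms $-i\sigma^2\Omega\,\cU^0$ and $\sigma^2\cS[Z_4]$ cancel. By Lemma \ref{crude} (ii) and (iii), what is left is
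$$\cS=\sigma^3\cS[Z_5^\flat]+\lambda^4\cS',$$
where both $\cS[Z_5^\flat]$ and $\cS'$ are regular and odd.

{\bf Step 3: the bootstrap.} Let $Y=\|y\|_{*,\tau}$. Lemmas \ref{key} and \ref{Young} show that the left side of \eqref{lead} is
\begin{equation}\label{boot}
\lessapprox\lambda^{1+\vartheta}+\lambda^4\tau^{1/2}+(\lambda^2\tau^{1/2}+\lambda^3\tau)Y+\lambda^2\tau Y^2.
\end{equation}
They also show that the integral in \eqref{lead}, with its factor $\sigma^3$, has norm $\lessapprox\lambda^3\tau^{1/2}$. As long as $Y\le\lambda/\varrho$, the last two terms of \eqref{boot} are $\lesssim\varrho^{89}Y$, by \eqref{small}. They can be absorbed, so $Y\lessapprox\lambda^{1+\vartheta}+\lambda^3\tau^{1/2}\lesssim\lambda$. Continuity in $\tau$ proves the first claim.

In the range of \eqref{lead} we have $\lambda\tau^{1/2}\gtrsim\varrho^{-50}$. Hence $\lambda^2\lesssim\varrho^{50}\lambda^3\tau^{1/2}$, and \eqref{boot} gives \eqref{lead}.
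\end{proof}

\subsection{Bounds on the perturbation series}
For a field $V$ and a form $P$ write
$$L^{-1/2}\sum_\xi V_{(+,\xi)}(b(t))e^{i\xi x}=\sum_j\sigma^jV^{(j)}(t,x),\qquad P(b(t))=\sum_j\sigma^jP^{(j)}(t).$$

\begin{proposition}\label{series}
For $j\le m$, $t\le T$ and $x\in\T_R$,
$$\E|V^{(j)}(t,x)|^2\lessapprox\lambda^{-2j},\qquad\E\|\partial_\zeta V^{(j)}(t)\,\Pi\|_{HS}^2\lessapprox R^2\lambda^{-2j},\qquad\mathrm{Var}\big(L^{-1}P^{(j)}(t)\big)\lessapprox R^{-1}\lambda^{-2j}.$$
\end{proposition}

\begin{proof}
Regard $b(t)$ as a polynomial in the coordinates $g_k$ of $g_K$ and in $\zeta$. Let
$$\mathcal D=\sum_{\uk}Y(\uk)\,\partial_{g_{k_1}}\cdots\partial_{g_{k_r}},\qquad\|Y\|_{\ell^2}\le1,\quad r\lesssim1,$$
possibly composed with one derivative $\partial_{\zeta_k}$ in the range of $\Pi$. We assume that there is at least one derivative in total. Define the polynomial
$$\cY(t)=e^{-\cW(t)}\,\E\,\mathcal De^{J\cdot z(t)}.$$

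The functions $e^{\cW}\cY$ and $e^{\cW}$ solve the same linear equation. So $\cY$ solves the linearization of \eqref{Hopf}, and likewise along the flow $\mathcal M_s$. At $s=0$ it equals $\sum Y(\uk)J^{\uk}$, and the derivative in $\zeta_k$ multiplies it by $J_k$ at $s=1$. Lemma \ref{crude} (i) gives $\|\cY(0)\|\lesssim1$.

By Proposition \ref{cum}, $\|\cW(t)-\cC\|_*\lessapprox\lambda$. So the differential of $\cF_\cV$ at $\cW(t)$ differs from $\sigma^2\cA$ by an operator of norm $\lessapprox\lambda^3$. Lemmas \ref{key} (ii) and \ref{Young} now give
$$\|e^{it\wt\Omega}\cY\|_T\lessapprox1+(\lambda^2T^{1/2}+\lambda^3T)\|e^{it\wt\Omega}\cY\|_T.$$
Hence $\|\cY(t)\|\lessapprox1$ on $[0,T]$.

The constant term of $\cY$ is zero. Therefore $\E\,\mathcal DV_k(z)$ is the coefficient of $J_k$ in $D\cF_V(\cW)\cY$, and $L^{-1}\E\,\mathcal DP(z)$ is the differential of $\langle P\rangle$ at $\cW$ applied to $\cY$. By Lemma \ref{crude} (i),
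\begin{equation}\label{chaos1}
\big\|(\E\,\mathcal DV_k(z))_k\big\|_{\ell^2}\lessapprox1,\qquad\big|L^{-1}\E\,\mathcal DP(z)\big|\lessapprox L^{-1/2}.
\end{equation}
Only $\lessapprox L$ indices $k$ occur, so Cauchy--Schwarz gives $|\E\,\mathcal DV^{(j)}(t,x)|\lessapprox\lambda^{-j}$.

Finally, every polynomial $f$ of $g_K$ satisfies the chaos identity
$$\E|f|^2=\sum_{r\ge0}\frac1{r!}\sum_{\uk}n_K(\xi_1)\cdots n_K(\xi_r)\,\big|\E\,\partial_{g_{k_1}}\cdots\partial_{g_{k_r}}f\big|^2.$$
Take the supremum over $Y$ in the preceding bounds, and note that $\E V_k(z)=0$ by translation invariance. This proves the first and third claims. It also shows that each of the $\lessapprox R^2$ matrix entries of $\partial_\zeta V^{(j)}\Pi$ has second moment $\lessapprox\lambda^{-2j}$, which proves the second.
\end{proof}

\section{Long-term regularity: proof of Theorem \ref{Thm1}}\label{SecReg}

We may increase $N$, so we assume that $K^{10-N}\le R^{-110}$.

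{\bf Step 1: the event $\mathcal G$.} A Gaussian polynomial $f$ of degree $d$ with values in a Hilbert space satisfies $\|f\|_{L^q}\le q^{d/2}\|f\|_{L^2}$ for $q\ge2$; see \cite{Jan}. We apply this with $q=K$, so that $(RT)^{1/q}\le2$.

Space and time derivatives of $V(b(t))$ are again fields evaluated at $b(t)$. We combine Proposition \ref{series} with Sobolev's inequality on unit squares and Markov's inequality. Outside an event of probability $O(e^{-K})$, for $V\in\{\cB,|\partial_x|^{1/4}\cB,\mathsf Y\}$, $j\le m$ and $t\le T$,
\begin{equation}\label{good}
\|V^{(j)}(t)\|_{W^{10,\infty}}\lessapprox\lambda^{-j},\qquad\|\partial_\zeta V^{(j)}(t)\,\Pi\|_{L^2\to H^{10}}\lessapprox R\lambda^{-j}.
\end{equation}
In the same way, using the rapid decay of $n$, we may assume that
\begin{equation}\label{good0}
\|u(0)\|_{H^{N+2}}\lessapprox\eps R^{1/2},\qquad\|g-g_K\|_{H^{10}}+\|\mathcal Q(g)-\mathcal Q(g_K)\|_{H^{10}}\le R^{-100}.
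\end{equation}
Let $\mathcal G$ be the event on which \eqref{good} and \eqref{good0} hold. We work on $\mathcal G$ from now on.

{\bf Step 2: the approximate solution.} Set $a^\sharp=\sum_{j\le m}\eps^j\mathsf a_j$ and $\Phi^\sharp=\sum_{j\le m}\eps^j\Phi_j$. By \eqref{good},
\begin{equation}\label{app}
\||\partial_x|^{1/4}a^\sharp\|_{W^{10,\infty}}\lessapprox1,\qquad\|a^\sharp-\mathsf a_0\|_{L^\infty}\lessapprox\varrho,\qquad\|\Phi^\sharp\Pi\|_{L^2\to H^{10}}\le R^2.
\end{equation}
We claim that
\begin{equation}\label{resid}
\|\partial_ta^\sharp-X^\eps(a^\sharp)\|_{L^2}+\big\|(\partial_t\Phi^\sharp-DX^\eps(a^\sharp)\Phi^\sharp)\Pi\big\|_{L^2\to L^2}\le R^{-90}.
\end{equation}

For complex $|\sigma|\le\lambda$, the function $\mathsf a(\sigma)=\sum_{j\le m}\sigma^j\mathsf a_j$ has $H^{10}$ norm at most $R$. Its height satisfies $\|\sigma h\|_{C^3}\lessapprox\lambda$. By Lemma \ref{analytic} and Cauchy's estimates, $X^\sigma$ and its first two differentials are bounded by $R^5$, from $H^{10}$ to $L^2$, on the unit ball around $\mathsf a(\sigma)$. Therefore $X^\sigma(\mathsf a(\sigma))$ differs from its Taylor polynomial of degree $m$, at $\sigma=\eps$, by $O(\varrho^mR^5)$.

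That Taylor polynomial is the first term on the right of \eqref{eqa}. The second term, truncated at order $m$ and evaluated at $\sigma=\eps$, telescopes to $\eps^{m+1}\mathsf Y^{(m-1)}+\eps^{m+2}\mathsf Y^{(m)}$. Its $L^2$ norm is $O(\varrho^mR)$. The same argument applies to the derivative of \eqref{eqa} in $\zeta$, with an extra factor $R^2$. Now \eqref{resid} follows from \eqref{small}.

{\bf Step 3: high frequencies.} Let $a$ be the true solution and $w=a-a^\sharp$. By \eqref{good0}, $\|w(0)\|_{H^{10}}\le R^{-100}$. Assume that the solution exists on $[0,t_*]$, where $t_*\le T$, and that on this interval
\begin{equation}\label{hyp}
\|w\|_{H^{10}}\le R^{-30}.
\end{equation}
By \eqref{app}, $\|u\|_{W^{6,\infty}}\lessapprox\eps$. So \eqref{energy} applies at level $N+1$ with $\varepsilon=\lambda$. Since $\lambda^3T\ll1$, we obtain
\begin{equation}\label{HN}
\|u\|_{H^N}\lessapprox\eps R^{1/2}.
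\end{equation}
Split $w=w_{lo}+w_{hi}$ at frequency $(m+1)K$. Since $a^\sharp$ has no higher frequencies, \eqref{HN} and the choice of $N$ give $\|w_{hi}\|_{H^{10}}\le R^{-100}$.

{\bf Step 4: low frequencies.} By \eqref{resid} and \eqref{hyp},
$$\|\partial_tw-DX^\eps(a^\sharp)w\|_{L^2}\le R^5\|w\|_{H^{10}}^2+R^{-90}\le2R^{-55}.$$
The operator $iDX^\eps(a^\sharp)$ is symmetric, because the system is Hamiltonian. So the linear terms cancel in the symplectic pairing of $w$ with $\Phi^\sharp\Pi\zeta$, and
$$\Big|\frac d{dt}(iw,\Phi^\sharp\Pi\zeta)\Big|\le R^{-52}\|\zeta\|_{L^2}.$$
Integrating over a time at most $R$ gives $\|\Pi(\Phi^\sharp)^*iw\|_{L^2}\le2R^{-51}$. The contribution of $w_{hi}$ is at most $R^{-98}$. Also, each $\Phi_j^*iw_{lo}$ lies in the range of $\Pi$. Hence $\|(\Phi^\sharp)^*iw_{lo}\|_{L^2}\le R^{-50}$.

By \eqref{sympl},
$$\Phi^\sharp\,i\,(\Phi^\sharp)^*iw_{lo}=-w_{lo}+\sum_{j+j'>m}\eps^{j+j'}\Phi_j\,i\,\Phi_{j'}^*iw_{lo}.$$
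By \eqref{good} the sum has norm $O(\varrho^mR^4\|w\|_{L^2})$, and by \eqref{app} the left side has norm at most $R^{-48}$. We conclude that $\|w\|_{H^{10}}\le R^{-47}$, which improves \eqref{hyp}.

By continuity, \eqref{HN} and the continuation criterion, the solution exists on $[0,T]$ and satisfies \eqref{hyp} there. Since $\mathsf a_0=e^{-it\wt\omega(-i\partial_x)}g_K$, the bounds \eqref{conc1} follow from \eqref{good0}, \eqref{app} and \eqref{HN}, with $c=\min(\theta,\kappa)/3$. \qed

\section{The kinetic limit: proof of Theorem \ref{Thm2}}\label{SecKin}

Let $\vartheta=1$, $\frac12\eps^{-2-\delta}\le t\le T$ and $\eta=\lambda^3t^{1/2}$. We abbreviate $\langle P\rangle_{\cW(s)}$ to $\langle P\rangle_s$. By Proposition \ref{cum}, $\|y\|_{*,t}\lessapprox\eta$.

Call an element of $\A$ {\it negligible} if its norm is $\lessapprox\varrho^{50}\lambda^6t$. Its value at $\sigma=\eps$ is then $o(\eps^6t)$. By \eqref{small} and the bound $\lambda t^{1/2}\gtrsim\varrho^{-50}$,
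\begin{equation}\label{negl}
\lambda^4+\lambda^2\eta+\lambda^4t^{1/2}\eta+\lambda^3t\eta^2\lesssim\varrho^{50}\lambda^6t.
\end{equation}

{\bf Step 1: a modified observable.} By the remark after Lemma \ref{NF}, the symbol $\chi_\Sigma Z_4/\Omega$ defines an even form $N_4$. It satisfies $\{N_4,N_\omega\}+\{N_\chi,Z_4\}=0$. Let $\wt N=N_\chi+\sigma^2N_4$. Then
$$\frac d{ds}\langle\wt N\rangle_s=\langle\mathcal E\rangle_s,\qquad\mathcal E=\{\wt N,N_{\wt\omega}+\cV\}=\sigma^3\{N_\chi,Z_5\}+\lambda^4\mathcal E',$$
where $\mathcal E$ and $\mathcal E'$ are odd forms.

We expand $\langle\mathcal E\rangle_s$ around the even polynomial $\cW^0$, using Lemma \ref{crude}. The constant term vanishes, and the terms of order at least two are $\lessapprox\lambda^3\eta^2$. By \eqref{Wick}, the linear term is
$$L^{-1}\big(\sigma^3\{N_\chi,Z_5\}^\flat+\lambda^4\mathcal E''\big)(\partial)\,e^{-is\wt\Omega}y(s)\big|_{J=0},$$
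where $\mathcal E''$ is odd and has symbols $\lessapprox1$.

By Cauchy--Schwarz and Lemma \ref{key} (i), the time-dependent functional defined by either of these two odd forms satisfies the hypotheses of Lemma \ref{Young} for the norm $\|\cdot\|_*$, up to a factor $\lessapprox1$. So the time integral of the $\mathcal E''$ term is $\lessapprox\lambda^4t^{1/2}\eta$. In the other term we may replace $y$ with its leading part in \eqref{lead}, at a negligible cost. In view of \eqref{negl},
\begin{equation}\label{kin1}
\langle\wt N\rangle_t-\langle\wt N\rangle_0=\sigma^6I(t)+\text{negligible},
\end{equation}
where
$$I(t)=\int_0^t\!\!\int_0^sL^{-1}\{N_\chi,Z_5\}^\flat(\partial)\,e^{-i(s-s')\wt\Omega}\cS[Z_5^\flat]\big|_{J=0}\,ds'ds.$$

{\bf Step 2: the collision integral.} Only degrees $3$ and $5$ contribute to $I(t)$. In each degree the product of the two odd symbols is even. So the time integral may be replaced with its even part $tF_t(\wt\Omega)$, where
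$$F_t(x)=\frac{1-\cos tx}{tx^2},\qquad\int_\R F_t\,dx=\pi,\qquad0\le F_t(x)\lesssim\frac t{1+t^2x^2}.$$
In degree $3$, Lemma \ref{NF} (i) gives $|\wt\Omega|\ge|\Omega|/2\gtrsim\min|\xi_j|^{1/2}$. That contribution is $\lessapprox L^{-2}\sum(\min|\xi_j|)^{-1}\lessapprox1$. The form $\{N_\chi,Z_5\}$ has symbol $i\chi_\Sigma Z_5$, so \eqref{source} gives
\begin{equation}\label{kin2}
\frac{I(t)}t=5!\,L^{-4}\sum_{p(\uk)=0}\chi_\Sigma Z_5^2\,\Theta\,F_t(\wt\Omega)+o(1).
\end{equation}

Among any four of the frequencies there is one of size at least $\frac14\max|\xi_j|$. By Lemma \ref{NF} (iv) and the decay of $n$, uniformly in $K$,
$$|\chi_\Sigma Z_5^2\Theta|\lesssim\langle\uk\rangle^{-20}\min|\xi_j|^{1/2}.$$
Consider the shell $\max|\xi_j|\in[\Lambda/2,\Lambda]$. Since $\sum\iota_j\ne0$ and $\sum\iota_j\xi_j=0$, two of the frequencies differ by at least $\Lambda/10$. Applying \eqref{count} to that pair gives
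$$L^{-4}\sum_{\text{shell}}F_t(\wt\Omega)\lesssim\Lambda^3(\Lambda^{1/2}+t/R).$$
Hence the region where $\min|\xi_j|\le\beta$ or $\max|\xi_j|\ge1/\beta$ contributes $O(\beta^{1/2})$ to \eqref{kin2}, uniformly in $\eps$.

For fixed $\beta$, localize to the complementary region with a continuous cutoff. There the amplitude is uniformly continuous and $n_K=n$ for small $\eps$. Moreover $\wt\Omega\to\Omega$ in $C^1$, and $\nabla\Omega\ne0$ on the momentum hyperplane because two frequencies differ. We have $|F_t'(x)|\lesssim t^2(1+t^2x^2)^{-1}$ and $t/R\to0$. So the Riemann sum can be replaced with $(2\pi)^{-4}$ times the corresponding integral. Using $\wt\Omega$ as a local coordinate, we see that $F_t(\wt\Omega)$ converges to $\pi\delta_0(\Omega)$.

Now let $\beta\to0$; the shell bound also shows that the limiting integral converges absolutely. By strict subadditivity of $\omega$, the phase $\Omega$ has no zeros if four or five signs agree. The remaining $20$ sign patterns give equal contributions. Since $2\pi\cdot20\cdot5!\cdot\pi\,(2\pi)^{-4}(5!)^{-2}=(48\pi^2)^{-1}$, we obtain
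\begin{equation}\label{kin3}
\frac{2\pi I(t)}t=\int_\R\chi\,\mathcal K(n)\,d\xi+o(1).
\end{equation}

{\bf Step 3: return to the physical variable.} Write
$$N_\chi\circ\cB=\wt N+\sigma P_3+\sigma^2P',\qquad P_3=\{N_\chi,F_3\},$$
where $P'$ is a form. By Lemma \ref{crude} (i), both $\langle P'\rangle_t$ and $\langle P'\rangle_0$ differ from $\langle P'\rangle_{\cW^0}$ by $\lessapprox\eta$. So the increment of $\sigma^2\langle P'\rangle$ is negligible.

At time $0$ we have $\mathcal M=\mathrm{Id}+O(\sigma^2)$, and the $\sigma^j$ coefficient of $P_3\circ\mathcal M$ has degree $3+j$. Gaussian moments of odd degree vanish, so $\langle P_3\rangle_0$ has norm $\lessapprox\lambda^3$.

The symbol of $P_3$ is $i\chi_\Sigma F_3$. By Lemma \ref{NF} (i), $iP_3/\Omega$ is the symbol of a form $G_3$, and $\{G_3,N_\omega\}=P_3$. Thus
$$\langle P_3\rangle_s=\frac d{ds}\langle G_3\rangle_s-\big\langle\{G_3,\eps^2N_\Gamma+\cV\}\big\rangle_s.$$
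The polynomial $\cW^0$ has only terms of even degree. So every form of odd degree has average $\lessapprox\eta$ for $s\le t$. This applies to $G_3$ and to the terms of the last bracket that have coefficient $\eps^2$ or $\sigma^2$. The other terms of the bracket are $\lessapprox\lambda^3$. Consequently
$$\Big\|\sigma\eps\int_{t-1/\eps}^t\langle P_3\rangle_s\,ds\Big\|\lessapprox\lambda^2\eta+\lambda^4,$$
which is negligible.

{\bf Step 4: conclusion.} Let $t\ge\eps^{-2-\delta}$. Define $\Delta^\sharp$ like $\Delta_\chi(t)$, but with $S_\chi(s)$ replaced by the value at $\sigma=\eps$ of $2\pi L^{-1}(N_\chi\circ\cB)(b(s))$. By \eqref{kin1}, \eqref{kin3} and Step 3,
$$\E\Delta^\sharp=\eps^6t\Big(\int_\R\chi\,\mathcal K(n)\,d\xi+o(1)\Big).$$
Proposition \ref{series} gives $\mathrm{Var}\,\Delta^\sharp\lessapprox R^{-1}$.

On $\mathcal G$, the truncated series differs from $2\pi L^{-1}N_\chi(a^\sharp)$ only by terms of order greater than $m$, which are $\lessapprox\varrho^m$ by \eqref{good}. Together with \eqref{hyp}, this gives $|\Delta_\chi(t)-\Delta^\sharp|\le R^{-20}$ on $\mathcal G$. The complement of $\mathcal G$ has probability $O(e^{-K})$, so by hypercontractivity it contributes less than any power of $\eps$ to the first two moments of $\Delta^\sharp$. This proves \eqref{conc2} and the variance bound.

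If $R\ge\eps^{-8}$, then $\eps^{-\delta}R^{-1}\le\eps^\delta(\eps^6t)^2$, and Chebyshev's inequality gives the last claim. \qed

\section{Proofs of Lemmas \ref{analytic} and \ref{NF}}\label{SecTech}

\subsection{Proof of Lemma \ref{analytic}}
Flatten the fluid domain by the map $(x,y)\mapsto(x,y+h(x))$. The Dirichlet integral becomes $\int_{y<0}\mathsf A\nabla F\cdot\nabla F$, where
$$\mathsf A=\begin{pmatrix}1&-h_x\\-h_x&1+h_x^2\end{pmatrix}.$$
Let $\mathsf E\phi=\nabla e^{y|\partial_x|}\phi$. Let $\mathsf P$ be the orthogonal projection in $L^2(\T_R\times\R_-)$ onto the gradients of functions that vanish on the boundary. The extension $F$ of $\phi$ is characterized by $\mathsf P\mathsf A\nabla F=0$ and $\nabla F=\mathsf E\phi+\mathsf P\nabla F$. Hence
$$G(h)=\mathsf E^*\mathsf A\big(I+\mathsf P(\mathsf A-I)\big)^{-1}\mathsf E.$$

The operators $\mathsf P$ and $\mathsf E$ commute with translations in $x$. So $\mathsf P$ is a contraction on $L^2_yH^2_x$, while $\mathsf E:H^{5/2}\to L^2_yH^2_x$ and $\mathsf E^*:L^2_yH^2_x\to H^{3/2}$ are bounded uniformly in $R$. The Neumann series shows that $G(h):H^{5/2}\to H^{3/2}$ is holomorphic and bounded for small complex $h\in C^3$.

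The system for $X^\sigma$ is
$$\partial_th=G(\sigma h)\phi,\qquad\partial_t\phi=-h-\frac\sigma2\phi_x^2+\frac\sigma2\,\frac{(G(\sigma h)\phi+\sigma h_x\phi_x)^2}{1+\sigma^2h_x^2}.$$
The lemma follows by applying $|\partial_x|^{-1/4}$ to the first equation, which costs $R^{1/4}$, and $|\partial_x|^{1/4}$ to the second, whose right side is bounded in $H^1$. \qed

\subsection{Proof of Lemma \ref{NF}}
{\bf Step 1: the symbols $H_r$.} With $D=-i\partial_x$, the homogeneous terms of $G(h)$ satisfy the recursion of Craig and Sulem \cite{CS}:
$$G_0=|D|,\qquad G_j=\frac1{j!}|D|^{j-1}Dh^jD-\sum_{l=1}^j\frac1{l!}|D|^lh^lG_{j-l}.$$
We have $H_r=\frac12\int\phi\,G_{r-2}\phi$. Every term of $G_j$, $j\ge1$, begins and ends with $D$ or $|D|$. By \eqref{defa}, $H_r$ is therefore a finite sum of continuous homogeneous symbols, each bounded by
\begin{equation}\label{quarter}
C\langle\uk\rangle^C\prod|\xi_j|^{1/4}.
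\end{equation}
The symbol $H_r$ is even, because replacing $k$ with $\bar k$ corresponds to $(h,\phi)(x)\mapsto(h,-\phi)(-x)$.

{\bf Step 2: three waves.} For $0<\alpha\le\beta$,
\begin{equation}\label{three}
\sqrt\alpha+\sqrt\beta-\sqrt{\alpha+\beta}=\frac{2\sqrt{\alpha\beta}}{\sqrt\alpha+\sqrt\beta+\sqrt{\alpha+\beta}}\ge\frac{\sqrt\alpha}2.
\end{equation}
The other three-wave phases are at least as large, which proves the first claim in (i). For the second, let $|\xi_1|$ be the smallest frequency. If $\iota_2\ne\iota_3$ then $|f_\Sigma|\lesssim|\xi_1|$. If $\iota_2=\iota_3$ then $|\Omega|\ge\max|\xi_j|^{1/2}$. In both cases the claim follows.

In $H_3=\frac12\int h(\phi_x^2-(|D|\phi)^2)$ the two frequencies of $\phi$ must have the same sign, so the frequency of $h$ is the largest. Thus $|H_3|\lesssim\min|\xi_j|^{3/4}\max|\xi_j|$, and $F_3$ is an odd form satisfying \eqref{quarter}.

The formal time-one flow of $\sigma F_3$ transforms $H^\sigma$ into $N_\omega+\sigma^2Y_4+\sigma^3Z_5+\cdots$, with even forms. The bound \eqref{quarter} is preserved by brackets. It also shows that each term tends to zero with its internal frequency, so omitting the zero mode does not affect continuity. This proves (iv), and the same properties hold for $Y_4$, which is homogeneous of degree $3$.

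{\bf Step 3: four waves.} We use the computation of Dyachenko--Zakharov and Craig--Worfolk \cite{DZ,CW}, as stated in \cite[Theorem 1.4]{BFP}. For $R=1$, the part of $Y_4$ supported on $\Omega=0$ is
$$\frac1L\sum_{\xi,\eta}\xi\eta\min(|\xi|,|\eta|)|b_\xi|^2|b_\eta|^2-\frac1{2L}\sum_\xi|\xi|^3|b_\xi|^4.$$
By homogeneity this gives the identity in (iii) for $Y_4$, and shows that $Y_4$ vanishes at all nontrivial rational resonances. We distinguish three regions.

{\it (a) At least three signs $\iota_j$ agree.} Let $\xi_{(3)}$ be the second smallest frequency in modulus. Subadditivity of $\omega$ and \eqref{three} give $|\Omega|\ge\frac12|\xi_{(3)}|^{1/2}$. By \eqref{quarter}, $Y_4/\Omega$ is polynomially bounded.

{\it (b) The signs are $(+,+,-,-)$ and an odd number of frequencies are negative.} By symmetry we may take $\xi_2=-s$, $\xi_3=v$, $\xi_4=v'$ and $\xi_1=s+v+v'$, with $s>0$ and $v\ge v'>0$. The phase
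$$\Omega=\sqrt{s+v+v'}+\sqrt s-\sqrt v-\sqrt{v'}$$
increases with $s$ and vanishes at $s_*=vv'/(\sqrt v+\sqrt{v'})^2\in[v'/4,v']$. Hence $|\Omega|\ge|\sqrt s-\sqrt{s_*}|$. These are the Benjamin--Feir resonances. The rational ones are dense, so $Y_4=0$ at $s=s_*$.

In this region every term of $Y_4$ is a product of powers of sums of $s,v,v'$, with at most one reciprocal of a three-wave phase. Applying $s\partial_s$ to any of these factors increases it by at most a constant. This follows from \eqref{three} and from the identity $\sqrt{\alpha+\beta}-\sqrt\beta=\alpha/(\sqrt{\alpha+\beta}+\sqrt\beta)$. Therefore
$$|Y_4|+|s\partial_sY_4|\lesssim\langle\uk\rangle^C(sv')^{1/4}.$$
If $s\notin[s_*/2,2s_*]$ then $|\Omega|\gtrsim(sv')^{1/4}$. Otherwise, integrating from $s_*$ gives $|Y_4|\lesssim\langle\uk\rangle^Cs^{-1/2}|s-s_*|$. In both cases $Y_4/\Omega$ is polynomially bounded.

{\it (c) The signs are $(+,+,-,-)$ and an even number of frequencies are negative.} If all frequencies have the same sign, then $\Omega$ is, up to sign, the integral of $\omega''$ over a rectangle with sides $|\xi_1-\xi_3|$ and $|\xi_1-\xi_4|$. Otherwise we may assume $\xi_1,\xi_3>0>\xi_2,\xi_4$, and then
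$$\Omega=(\xi_1-\xi_3)\Big(\frac1{\omega(\xi_1)+\omega(\xi_3)}+\frac1{\omega(\xi_2)+\omega(\xi_4)}\Big).$$
Both formulas give the lower bound in (ii).

{\bf Step 4: the transformation.} Let $F_4=iY_4/\Omega$ in regions (a) and (b), and let $F_4=0$ in region (c) and where $\Omega=0$. This is an odd form. Let $\cB$ be the composition of the formal time-one flows of $\sigma F_3$ and $\sigma^2F_4$. The second flow replaces $Y_4$ with its restriction $Z_4$ to region (c), which contains the points in (iii). It does not change $Z_5$, because there is no cubic term, and it keeps all the forms even. \qed

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the Cauchy problem for gravity water waves, Invent. Math. 198 (2014).
\bibitem{BN} D. J. Benney and A. C. Newell, Random wave closures, Stud. Appl. Math. 48 (1969).
\bibitem{BFP} M. Berti, R. Feola and F. Pusateri, Birkhoff normal form and long time existence for periodic gravity water waves, Comm. Pure Appl. Math. 76 (2023); arXiv:1810.11549.
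\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani and J. Shatah, Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation, Invent. Math. 225 (2021).
\bibitem{CG} C. Collot and P. Germain, On the derivation of the homogeneous kinetic wave equation, Comm. Pure Appl. Math. 78 (2025).
\bibitem{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, J. Comput. Phys. 108 (1993).
\bibitem{CW} W. Craig and P. A. Worfolk, An integrable normal form for water waves in infinite depth, Phys. D 84 (1995).
\bibitem{DH1} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023).
\bibitem{DH2} Y. Deng and Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.
\bibitem{DIP1} Y. Deng, A. D. Ionescu and F. Pusateri, On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates, Comm. Pure Appl. Math. 78 (2025), 211--322.
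\bibitem{DIP2} Y. Deng, A. D. Ionescu and F. Pusateri, On the wave turbulence theory of 2D gravity waves, II: propagation of randomness, arXiv:2504.14304.
\bibitem{DIP3} Y. Deng, A. D. Ionescu and F. Pusateri, Local well-posedness of wave kinetic equations associated with water waves, arXiv:2610.28549.
\bibitem{DLZ} A. I. Dyachenko, Y. V. Lvov and V. E. Zakharov, Five-wave interaction on the surface of deep fluid, Phys. D 87 (1995), 233--261.
\bibitem{DZ} A. I. Dyachenko and V. E. Zakharov, Is free-surface hydrodynamics an integrable system?, Phys. Lett. A 190 (1994).
\bibitem{Has} K. Hasselmann, On the non-linear energy transfer in a gravity-wave spectrum, Part 1, J. Fluid Mech. 12 (1962).
\bibitem{Jan} S. Janson, Gaussian Hilbert Spaces, Cambridge University Press, 1997.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, Comm. Math. Phys. 244 (2004).
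\bibitem{Lu} H. L\"u, The wave kinetic theory for quasilinear MMT equation, arXiv:2608.22710.
\bibitem{LM} J. Lukkarinen and M. Marcozzi, Wick polynomials and time-evolution of cumulants, J. Math. Phys. 57 (2016).
\bibitem{Va} K. D. Vassilev, One-dimensional wave kinetic theory, Comm. Math. Phys. 406 (2025).
\bibitem{VW} K. D. Vassilev and B. Wu, Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system, arXiv:2605.19308.
\bibitem{You} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, Acta Math. 67 (1936).
\end{thebibliography}

\end{document}
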